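\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Sk}{\mathcal{S}_k}
\newcommand{\fa}{\mathsf{a}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Fully anisotropic parabolic equations with non-differentiable coefficients: continuity and Lipschitz bounds for arbitrary exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study bounded weak solutions of monotone parabolic equations whose growth is given by a fully anisotropic doubling Young function and whose coefficients are only measurable in time. Solutions are H\"older continuous if the coefficients are continuous in space, or have small oscillation. Under a Dini-type condition they are Lipschitz in space, with a scale-invariant estimate. No closeness of the growth exponents, variational structure or differentiability of the operator is required. The Lipschitz bound extends to anisotropic variable exponent and double-phase equations. For the anisotropic Trudinger equation we prove continuity with no restriction on the spread of the exponents, which answers a question of Ciani, Galeotti and Skrypnik.
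\end{abstract}

\section{Introduction}

The method of De Giorgi \cite{DeG} has two steps. Energy inequalities for the truncations of a solution give first an $L^\infty$ bound, and then a reduction of the oscillation. Both steps were carried over to uniformly parabolic equations in \cite{LSU} and to the parabolic $p$-Laplacian in \cite{DiB}. Consider instead, in $\Omega_T=\Omega\times(0,T)$ with $\Omega\subset\R^N$ open, the anisotropic equation
\begin{equation}\label{model}
u_t-\sum_{i=1}^N D_i\big(a_i(x,t)|D_iu|^{p_i-2}D_iu\big)=0,\qquad p_i>1,
\end{equation}
its version with variable growth
\begin{equation}\label{variable}
u_t-\sum_{i=1}^N D_i\big(a_i(x,t)\,g_i(x,t,|D_iu|)\sgn D_iu\big)=0,
\end{equation}
and the doubly nonlinear anisotropic Trudinger equation
\begin{equation}\label{trudinger}
U_t-\sum_{i=1}^N D_i\big(a_i(x,t)\,U^{2-p_i}|D_iU|^{p_i-2}D_iU\big)=0,\qquad U\geqslant0 .
\end{equation}
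For such equations the first step is well understood. Ciani, Henriques, Savchenko and Skrypnik \cite{CHSS} prove local boundedness in a De Giorgi class that covers anisotropic, double-phase and doubly nonlinear operators. The second step is obstructed by the fact that the natural cylinders change shape with the height of the truncation. In this paper we avoid that step. We apply the first step to a function of twice as many space variables, and repeat it at every scale.

We begin with a structure that does not refer to coordinates. Let $\Phi:\R^N\to[0,\infty)$ be convex and even, vanishing exactly at the origin, and let there be $q>1$ such that
\begin{equation}\label{doubling}
\Phi(s\xi)\leqslant s^q\Phi(\xi)\qquad\text{for all } s\geqslant1,\ \xi\in\R^N .
\end{equation}
For $M>0$ we set
\[
\K_M:=\{\Phi\leqslant M\},\qquad |\xi|_M:=\inf\{s>0:\xi\in s\K_M\},\qquad H_M(x):=\max_{\xi\in\K_M}\xi\cdot x .
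\]
Thus $|\cdot|_M$ and $H_M$ are dual norms. Let $A:\Omega_T\times\R^N\to\R^N$ be a Carath\'eodory field with $A(x,t,0)=0$. We fix $L\geqslant1$, $r\geqslant2$, $\mu\geqslant0$ and a non-decreasing function $\omega\geqslant0$. We assume that for all $x,y\in\Omega$, a.e. $t$, every positive $M\geqslant\mu$ and all $\xi,\eta\in\K_M$,
\begin{align}
H_M\big(A(x,t,\xi)\big)&\leqslant LM,\label{A1}\\
\big(A(x,t,\xi)-A(x,t,\eta)\big)\cdot(\xi-\eta)&\geqslant L^{-1}M\,|\xi-\eta|_M^{\,r},\label{A2}\\
H_M\big(A(x,t,\xi)-A(y,t,\xi)\big)&\leqslant\omega(|x-y|)\,M.\label{A3}
\end{align}
We call $\{N,q,r,L\}$ the \emph{data}. For a constant $b\geqslant0$ we consider
\begin{equation}\label{eq}
u_t-\dv A(x,t,Du)=b\,A(x,t,Du)\cdot Du\qquad\text{in }\Omega_T .
\end{equation}

\begin{definition}
A bounded weak solution of \eqref{eq} is a function $u\in L^\infty(\Omega_T)$ with $Du\in L^1_{loc}(\Omega_T)$ and $\Phi(Du)\in L^1_{loc}(\Omega_T)$ that satisfies \eqref{eq} in the sense of distributions.
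\end{definition}

\begin{remark}
Let the $a_i$ lie between two positive constants. For every choice of $p_i>1$, equation \eqref{model} is of the form \eqref{eq} with $b=0$, $\Phi(\xi)=\sum_i|\xi_i|^{p_i}/p_i$, $\mu=0$ and $r=\max(2,p_1,\dots,p_N)$; see Section \ref{ex1}. Equation \eqref{trudinger} is the case $b=1$ for $u=\log U$.
\end{remark}

\subsection*{Novelty and Significance}
Solutions of \eqref{model} can be unbounded when the exponents are far apart \cite{Gia,Mar}. It is natural to ask whether boundedness is the only obstruction to regularity. In \cite{CGS} the continuity of bounded solutions of \eqref{model} is recorded as an open problem even for $a_i\equiv1$, and so is the continuity of solutions of \eqref{trudinger}.

We show that boundedness is the only obstruction as soon as the coefficients are continuous in $x$. The known gradient bounds for arbitrary distinct exponents are obtained by differentiating the equation, which is not possible for such coefficients. The classical perturbation argument of Schauder theory is not available either, since it needs a $C^{1,\alpha}$ estimate for the frozen equation, and we know of none in this generality. Our proof uses no frozen equation and no second derivatives. Singular and degenerate directions may occur together.

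\subsection*{Main Results}
For $z_0=(x_0,t_0)$ let $Q_{\vec\rho,\theta}(z_0):=\{|x_i-x_{0,i}|<\rho_i,\ i=1,\dots,N\}\times(t_0-\theta,t_0)$, and define
\[
\mathcal D(\rho):=\int_0^\rho\omega(s)^{\frac1{r-1}}\log\Big(e+\frac1{\omega(s)}\Big)\frac{ds}{s},
\]
where the integrand is zero if $\omega(s)=0$. This integral is finite, for instance, when $\omega(s)\leqslant Cs^\alpha$ with $\alpha>0$.

\begin{theorem}\label{th1}
Assume \eqref{doubling}--\eqref{A3}, and let $u$ be a bounded weak solution of \eqref{eq} with $b\osc_{\Omega_T}u\leqslant L$.

{\rm(i)} For each $\beta\in(0,1)$ there is $\varepsilon_\beta>0$, depending only on $\beta$ and the data, with the following property. If $\omega(0+)<\varepsilon_\beta$, then $u$ is locally H\"older continuous in $\Omega_T$, with exponent $\beta$ in the space variables.

{\rm(ii)} If $\mathcal D(1)<\infty$, then $u$ is locally Lipschitz in $x$ and locally $\frac12$-H\"older in $t$. Moreover, there are $\varepsilon,\gamma>0$, depending only on the data, such that if $Q_{\vec\rho,\theta}(z_0)\Subset\Omega_T$ and $\mathcal D(4|\vec\rho\,|)\leqslant\varepsilon$, then
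\begin{equation}\label{main}
\sup_{Q_{\vec\rho/2,\theta/2}(z_0)}\Phi(Du)\leqslant\gamma\bigg(\mu+\sum_{i=1}^N\Phi\Big(\frac{\lambda}{\rho_i}e_i\Big)+\frac{\lambda^2}{\theta}\bigg),\qquad\lambda:=\osc_{Q_{\vec\rho,\theta}(z_0)}u .
\end{equation}
\end{theorem}

\noindent The condition $b\osc u\leqslant L$ is void for $b=0$, and can always be met by enlarging $L$. For equation \eqref{model}, estimate \eqref{main} reads
\[
\sup_{Q_{\vec\rho/2,\theta/2}}\ \sum_{i=1}^N|D_iu|^{p_i}\leqslant\gamma\bigg(\sum_{i=1}^N\Big(\frac{\lambda}{\rho_i}\Big)^{p_i}+\frac{\lambda^2}\theta\bigg).
\]
So the bound that Caccioppoli's inequality gives for the average of the energy density holds pointwise.

Next we let the growth depend on $z=(x,t)$. Given $1<p\leqslant q$, let $\mathcal G(p,q)$ be the set of positive, locally Lipschitz functions $g$ on $(0,\infty)$ such that $p-1\leqslant sg'(s)/g(s)\leqslant q-1$ a.e. We put $g(0)=0$.

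\begin{theorem}\label{th2}
Let $g_i(z,\cdot)\in\mathcal G(p,q)$, let the $a_i$ be measurable, and let $a_i(z)$ and $g_i(z,1)$ lie in $[L^{-1},L]$. Suppose that for some $\alpha\in(0,1]$ and $0\leqslant\kappa<\alpha/q$ we have $|a_i(x,t)-a_i(y,t)|\leqslant L|x-y|^\alpha$ and
\begin{equation}\label{gcont}
|g_i(z,s)-g_i(z',s)|\leqslant L|z-z'|^\alpha\big(1+g_i(z,s)\big)\big(1+s\,g_i(z,s)\big)^\kappa
\end{equation}
for all $z,z'\in\Omega_T$ and $s>0$. If $u$ is a bounded distributional solution of \eqref{variable} with $|D_iu|\,g_i(\cdot,|D_iu|)\in L^1_{loc}(\Omega_T)$ for all $i$, then $Du\in L^\infty_{loc}(\Omega_T)$.
\end{theorem}

Our last result concerns the doubly nonlinear equation. We write $\bar p$ for the harmonic mean of the $p_i$.

\begin{theorem}\label{th3}
Let $p_1,\dots,p_N>1$.

{\rm(i)} Let the $a_i$ be measurable, between two positive constants, and uniformly continuous in $x$, uniformly in $t$. Every distributional solution $U$ of \eqref{trudinger} with $U,1/U\in L^\infty_{loc}$ and $D_iU\in L^{p_i}_{loc}$ is locally H\"older continuous. If the $a_i$ are H\"older continuous in $x$, uniformly in $t$, then $DU\in L^\infty_{loc}$.

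{\rm(ii)} Let $a_i\equiv1$ and $\bar p<N$, as in \cite{CGS}. Every non-negative local weak solution of \eqref{trudinger}, in the sense of \cite{CGS}, is continuous in $\Omega_T$ and locally Lipschitz in $x$ on $\{U>0\}$.
\end{theorem}

\begin{remark}
Continuity of the coefficients does not give a gradient bound, even for linear elliptic equations \cite{JMV}. We do not claim that our Dini condition, or the bound on $\kappa$, is optimal. Coefficients that are merely measurable in $x$, with large oscillation, are not covered.
\end{remark}

\subsubsection*{Structure of the Proof}
Suppose that $u(x,t)-u(y,t)\leqslant H_M(x-y)+\lambda$ in a large cylinder. This is trivially true for $\lambda=\osc u$. We show that $\lambda$ can be halved at the cost of a slight increase of $M$. To do so we study $V=u(x,t)-u(y,t)-\psi(x,y,t)$, where $\psi$ is a Lipschitz barrier. Coercivity puts $V$ in a De Giorgi class in $2N$ space variables. Monotonicity shows that, on each of its super-level sets, $V$ is almost invariant under the translations $(x,y)\mapsto(x+h,y+h)$. On the other hand, a few translations by $h=x-y$ always lead out of these sets. Hence the super-level sets are small, and the $L^\infty$ estimate for $V$ concludes the step.

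Doubling the variables to bound a gradient goes back to Kruzhkov \cite{Kru} and to Ishii and Lions \cite{IL}; see \cite{Dem} for anisotropic equations. Here their pointwise maximum principle is replaced by the truncation method of \cite{DeG,Sta}. The proofs are self-contained, except for that of Theorem \ref{th3}(ii), which also uses two estimates from \cite{CHSS,CGS}.

\subsubsection*{Comparison with known literature}
For the stationary version of \eqref{model} with $a_i\equiv1$, bounded solutions are Lipschitz when all $p_i\geqslant2$ by Bousquet and Brasco \cite{BB}, and when all $p_i\leqslant2$ by Bousquet, Brasco and Leone \cite{BBL}. Lee, Ok and Stroffolini treat orthotropic Orlicz growth in \cite{LOS1}, and prove $C^{1,\alpha}$ regularity for $p_i\geqslant2$ in \cite{LOS2}. The parabolic equation with $a_i\equiv1$ and $p_i=p\geqslant2$ is treated in \cite{BBLV}. Parabolic gradient bounds under $(p,q)$-growth are proved in \cite{DF}, for Sobolev coefficients and $q$ close to $p$. For H\"older coefficients, the nonuniformly elliptic Schauder theory of De Filippis and Mingione \cite{DFM1,DFM2} requires $q/p<1+\alpha/N$. Their structure conditions differ from ours. Under \eqref{doubling}--\eqref{A3}, bounded solutions need no such restriction, in either the elliptic or the parabolic case. For measurable coefficients and special configurations of the exponents, see for example \cite{LS}. A partial result on the continuity for \eqref{trudinger}, under a restriction on the spread of the $p_i$, is discussed in \cite{CGS}.

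\vskip0.2cm\noindent{\bf Structure of the paper:} Section \ref{aux} contains the energy identity in doubled variables and some elementary lemmas. The three theorems are proved in Section \ref{proofs}. In Section \ref{examples} we verify the hypotheses for the model equations.

\section{Auxiliary material}\label{aux}

By convexity and \eqref{doubling}, for $s\geqslant1$,
\begin{equation}\label{incl}
s^{1/q}\K_M\subset\K_{sM}\subset s\K_M,\qquad s^{1/q}H_M\leqslant H_{sM}\leqslant sH_M .
\end{equation}
Also, $|\xi|_M=1$ if $\Phi(\xi)=M$, and $DH_M\in\K_M$ a.e.

For Theorem \ref{th2} we need to allow an extra flux, of which only the sign is controlled. A subscript $\delta$ denotes convolution with a standard mollifier of radius $\delta$ in $\R^{N+1}$.

\begin{definition}\label{adm}
A pair $(u,\sigma)$ is admissible if $u$ is bounded, the functions $\Phi(Du)$, $\sigma$ and $\sigma\cdot Du$ are locally integrable, $u_t=\dv\sigma+b\,\sigma\cdot Du$ in distributions, and
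\begin{equation}\label{moll}
\sigma_\delta\cdot Du_\delta\to\sigma\cdot Du\quad\text{in }L^1_{loc}\quad\text{as }\delta\to0 .
\end{equation}
We write $\sigma=A(x,t,Du)+G$. We say that $G$ is outward at level $M$ if, almost everywhere, $G\cdot(Du-\zeta)\geqslant0$ for all $\zeta\in3\K_M$.
\end{definition}

\noindent If $G$ is outward at some level, it is outward at all lower levels.

\begin{lemma}\label{lem-adm}
If $u$ is a bounded weak solution of \eqref{eq}, then $(u,A(x,t,Du))$ is admissible, with $G=0$.
\end{lemma}

\begin{proof}
By \eqref{A1}, $|A(z,\xi)\cdot\eta|\leqslant L(\mu+\Phi(\xi)+\Phi(\eta))$. This gives the required integrability and, by Jensen's inequality, $|\sigma_\delta\cdot Du_\delta|\leqslant L(\mu+2[\Phi(Du)]_\delta)$. The right-hand side converges in $L^1_{loc}$, so \eqref{moll} follows from Vitali's theorem.
\end{proof}

\begin{lemma}\label{lem-energy}
Let $(u,\sigma)$ be admissible, let $B\times(t_1,t_2)\Subset\Omega_T$ be open, and let $\psi$ be Lipschitz on $\R^{2N+1}$. Suppose that
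\[
V(x,y,t):=u(x,t)-u(y,t)-\psi(x,y,t)
\]
is non-positive a.e. near the parabolic boundary of $B\times B\times(t_1,t_2)$. Put $f:=(V-k)_+$ and $w:=c\,e^{bu(x,t)}$, with a constant $c>0$. Then for a.e. $k>0$ and a.e. $s\in(t_1,t_2)$,
\begin{multline}\label{identity}
\frac12\iint wf^2\,dx\,dy\,\Big|_{t=s}+\int_{t_1}^s\!\iint w(1+bf)\big[\sigma(x,t)\cdot D_xf-\sigma(y,t)\cdot D_yf\big]\\
=\int_{t_1}^s\!\iint wf\big[b\,\sigma(y,t)\cdot D_y\psi-\psi_t\big].
\end{multline}
\end{lemma}

\begin{proof}
Suppose first that $u$ and $\sigma$ are smooth. Then
\[
\partial_t\big(\tfrac12wf^2\big)=\big(f+\tfrac b2f^2\big)\,w\,u_t(x,t)-wf\,u_t(y,t)-wf\psi_t .
\]
We integrate in $x$ and $y$. Since $w\,u_t(x,t)=\dv_x(w\sigma(x,t))$, the first term gives $-\iint w(1+bf)\,\sigma(x,t)\cdot D_xf$. Since $Du(y,t)=-D_yV-D_y\psi$, the second gives
\[
\iint w\,\sigma(y,t)\cdot\big(D_yf-bf\,Du(y,t)\big)=\iint w\,\sigma(y,t)\cdot\big((1+bf)D_yf+bfD_y\psi\big).
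\]
This proves \eqref{identity} in the smooth case.

In general, $(u_\delta,\sigma_\delta)$ solves the equation up to the error $b[(\sigma\cdot Du)_\delta-\sigma_\delta\cdot Du_\delta]$, which tends to zero in $L^1_{loc}$. The function $u_\delta(x,t)-u_\delta(y,t)-\psi$ is an average of translates of $V$, up to $O(\delta)$. For fixed $k$ and $s$ and small $\delta$, it is therefore less than $k$ in a fixed collar inside the parabolic boundary, for $t<s$. So the computation applies to the mollified pair, and the error is multiplied by uniformly bounded functions. Every other space-time integrand is a sum of products of two factors. One is $1$, $\sigma_\delta$ or $\sigma_\delta\cdot Du_\delta$, evaluated at $(x,t)$ or at $(y,t)$, and converges in $L^1$. The other is uniformly bounded, and converges a.e. provided $|\{V=k\}|=0$. The term at time $s$ converges for a.e. $s$. We may thus let $\delta\to0$.
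\end{proof}

The next lemma is the classical $L^\infty$ estimate of \cite{DeG,Sta}, in the form we need.

\begin{lemma}\label{lem-DG}
Let $n\geqslant2$, let $I$ be a bounded interval, and let $W\in L^1(I;W^{1,1}(\R^n))$ be non-negative and bounded, with bounded support. Suppose that for a.e. $k>0$
\[
\sup_{t\in I}\int(W-k)_+^2+\int_I\!\int|D(W-k)_+|\leqslant C\,|\{W>k\}| .
\]
Then $\sup W\leqslant k+\gamma(n,C)\,Y(k)^{\frac1{n+3}}$ for every $k>0$, where $Y(k):=\int_I\int(W-k)_+$.
\end{lemma}

\begin{proof}
Let $f=(W-k)_+$ and $m(k)=|\{W>k\}|$. By the inequalities of H\"older and Sobolev,
\[
\int_I\!\int f^{1+\frac2n}\leqslant\int_I\Big(\int f^{\frac n{n-1}}\Big)^{\frac{n-1}n}\Big(\int f^2\Big)^{\frac1n}\leqslant\gamma\,m(k)^{1+\frac1n}.
\]
H\"older's inequality then gives $Y(k)\leqslant\gamma\,m(k)^{\frac{n+3}{n+2}}$. The function $Y$ is Lipschitz and $Y'=-m$ a.e. Hence $(Y^{\frac1{n+3}})'\leqslant-1/\gamma$ as long as $Y>0$, and the claim follows.
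\end{proof}

\begin{lemma}\label{lem-mono}
Let $g\in\mathcal G(p,q)$, $r=\max(2,q)$ and $F(\xi)=g(|\xi|)\xi/|\xi|$. If $|\xi|,|\eta|\leqslant\ell$, then
\[
(F(\xi)-F(\eta))\cdot(\xi-\eta)\geqslant c(p,q)\,\ell g(\ell)\Big(\frac{|\xi-\eta|}{\ell}\Big)^r .
\]
\end{lemma}

\begin{proof}
For $0<|\zeta|\leqslant\ell$ we have $DF(\zeta)\geqslant\min(1,p-1)\,g(|\zeta|)/|\zeta|$ and $g(|\zeta|)\geqslant(|\zeta|/\ell)^{r-1}g(\ell)$. Integrate along the segment from $\eta$ to $\xi$. On at least half of it, $|\zeta|\geqslant|\xi-\eta|/4$.
\end{proof}

\subsection{Notation}
The letter $\gamma$ denotes positive constants that depend only on the data and need not be the same at each occurrence. Suprema and oscillations are essential ones. The intrinsic cylinders are
\[
\Q^M_\rho(z_0):=\{x:H_M(x-x_0)<\rho\}\times(t_0-\rho^2/M,\,t_0).
\]
They decrease as $M$ increases, and by \eqref{incl} their diameter tends to zero as $M\to\infty$. The \emph{width} of a cylinder is the Euclidean diameter of its base. An inequality involving $u(x,t)-u(y,t)$ holds \emph{in} a cylinder if it holds for a.e. $(x,y,t)$ such that both $(x,t)$ and $(y,t)$ lie in that cylinder.

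\section{Continuity and Gradient Bounds: Proof of Theorems \ref{th1}--\ref{th3}}\label{proofs}

The three proofs share the following lemmas. In them \eqref{doubling}--\eqref{A3} are in force and $(u,\sigma)$ is admissible.

\begin{lemma}\label{lem-step}
There are $\gamma_0\geqslant1$ and $\tau_0\in(0,1/e)$, depending only on the data, such that
\[
\vartheta(\tau):=\gamma_0\,\tau\log(1/\tau)\leqslant1\qquad\text{for }0<\tau\leqslant\tau_0,
\]
and the following holds for such $\tau$. Let $M\geqslant\mu$ and $\lambda$ be positive, and let $\Q:=\Q^M_{3\tau^{-r}\lambda}(z_0)\Subset\Omega_T$ have width at most $d$. Assume that $\omega(d)\leqslant\tau^{r-1}$, that $b\max(\lambda,\osc_\Q u)\leqslant L$, and that $G$ is outward at level $M$. If
\begin{equation}\label{hyp}
u(x,t)-u(y,t)\leqslant H_M(x-y)+\lambda\qquad\text{in }\Q,
\end{equation}
then for a.e. $(x,y,t)$ with $(x,t)\in\Q$ and $(y,t)\in\Q^M_\lambda(z_0)$,
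\begin{equation}\label{concl}
u(x,t)-u(y,t)\leqslant(1+\vartheta(\tau))H_M(x-y)+\lambda/2 .
\end{equation}
\end{lemma}

\begin{proof}
We write $\vartheta=\vartheta(\tau)$ and $R=\tau^{-r}$. The numbers $\gamma_0$ and $\tau_0$ are chosen in Step 5. Until then we use only that $1/R\leqslant\tau\leqslant\vartheta\leqslant1$, and no constant depends on $\gamma_0$.

\medskip\noindent\emph{Step 1. Normalization and barrier.}
By John's theorem on symmetric convex bodies \cite{John}, there is an invertible matrix $J$ with $|x|\leqslant H_M(Jx)\leqslant\sqrt N|x|$. We pass to the function $\lambda^{-1}u(x_0+\lambda Jx,\,t_0+\lambda^2t/M)$. Accordingly, we replace $\Phi(\xi)$, $A(\cdot,\xi)$, $G$ and $b$ by
\[
M^{-1}\Phi(J^{-T}\xi),\qquad M^{-1}J^{-1}A(\cdot,J^{-T}\xi),\qquad M^{-1}J^{-1}G,\qquad b\lambda .
\]
This change of variables preserves the equation, the identity \eqref{identity} and the data. So we may assume that $z_0=0$ and $M=\lambda=1$, that $b\leqslant L$ and $b\osc_\Q u\leqslant L$, and that \eqref{A1}--\eqref{A3} hold in $\Q$ at all levels $\geqslant1$, with $\tau^{r-1}$ in place of $\omega$. With $H:=H_1$ and $\K:=\K_1$ we have $|x|\leqslant H(x)$, and $|\xi|\leqslant\sqrt N$ on $\K$. Define
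\[
\psi:=(1+\vartheta)H(x-y)+\frac{H(y)+|t|}{R},\qquad V:=u(x,t)-u(y,t)-\psi .
\]
By \eqref{hyp}, $V\leqslant1$ and
\begin{equation}\label{supp}
\{V>0\}\subset\big\{H(x-y)<1/\vartheta,\ H(y)<R,\ -R<t<0\big\}.
\end{equation}
In particular $H(x)<2R$ on this set, so Lemma \ref{lem-energy} applies in $\Q$. We extend $V_+$ by zero to $\R^{2N}\times(-9R^2,0)$. Denote by $\partial:=D_x+D_y$ the gradient along the diagonal. Then
\begin{equation}\label{psi}
D_x\psi,\ D_y\psi\in3\K,\qquad\partial\psi\in R^{-1}\K,\qquad|\psi_t|=R^{-1}.
\end{equation}
We use the abbreviations
\begin{gather*}
\xi=Du(x,t),\quad\eta=Du(y,t),\quad\fa=A(x,t,\xi),\quad\fa'=A(y,t,\eta),\quad E=\max\{1,\Phi(\xi),\Phi(\eta)\},\\
\Sk=\{V>k\},\quad f=(V-k)_+,\quad w=e^{b(u(x,t)-\inf_\Q u)},\quad\tilde w=w(1+bf).
\end{gather*}
Note that $0\leqslant f\leqslant1$ and $1\leqslant w\leqslant\tilde w\leqslant\gamma$.

\medskip\noindent\emph{Step 2. The coercive inequality.}
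Move all the terms of \eqref{identity} that contain $G$ to the left-hand side. On $\Sk$ they add up to
\[
\tilde w\Big[G(x,t)\cdot(\xi-D_x\psi)+G(y,t)\cdot\Big(\eta+\frac{D_y\psi}{1+bf}\Big)\Big],
\]
which is non-negative by \eqref{psi}, because $G$ is outward. Hence, for a.e. $k>0$ and a.e. $s<0$,
\begin{equation}\label{basic}
\frac12\iint wf^2\Big|_{t=s}+\iiint_{\{t<s\}}\tilde w\,(\fa\cdot D_xf-\fa'\cdot D_yf)\leqslant\iiint_{\{t<s\}}wf\,(b\,\fa'\cdot D_y\psi-\psi_t).
\end{equation}
We apply the structure conditions at the level $E$. From \eqref{A1} and \eqref{incl},
\begin{equation}\label{flux}
H(\fa),\ H(\fa')\leqslant LE^{1-1/q}.
\end{equation}
From \eqref{A2} and $A(\cdot,0)=0$, both $\fa\cdot\xi$ and $\fa'\cdot\eta$ are non-negative. If $E>1$, then $|\xi|_E=1$ or $|\eta|_E=1$, so one of them is at least $E/L$. Therefore, on $\Sk$,
\[
\tilde w\,(\fa\cdot D_xV-\fa'\cdot D_yV)-wf\,(b\,\fa'\cdot D_y\psi-\psi_t)\geqslant\frac{E-1}L-\gamma E^{1-1/q}\geqslant\frac E{2L}-\gamma .
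\]
Thus for a.e. $k>0$,
\begin{equation}\label{I}
\sup_t\iint f^2+\iiint_{\Sk}E\leqslant\gamma|\Sk| .
\end{equation}
By \eqref{incl} we have $|D_xV|+|D_yV|\leqslant\gamma E$. So Lemma \ref{lem-DG} applies to $V_+$ with $n=2N$, and gives
\begin{equation}\label{supV}
\sup V\leqslant k+\gamma\,Y(k)^{\frac1{2N+3}},\qquad Y(k):=\iiint(V-k)_+ .
\end{equation}

\medskip\noindent\emph{Step 3. The inequality along the diagonal.}
Since $D_yw=0$ and $D_xw=bw(D_xV+D_x\psi)$, we have
\[
\tilde w\,D_yf=D_y\big(w(f+\tfrac b2f^2)\big),\qquad\tilde w\,D_xf=D_x(wf)-b\,wf\,D_x\psi .
\]
Now $\fa$ does not depend on $y$, $\fa'$ does not depend on $x$, and $f$ has compact support in $(x,y)$. Hence
\[
\iiint\tilde w\,\fa\cdot D_yf=0,\qquad-\iiint\tilde w\,\fa'\cdot D_xf=b\iiint wf\,\fa'\cdot D_x\psi .
\]
Fubini's theorem applies because the integrands are bounded by $\gamma E$, by \eqref{A1}. In \eqref{basic} we drop the first term, let $s\uparrow0$, and add these two identities. We obtain
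\[
\iiint_{\Sk}\tilde w\,(\fa-\fa')\cdot\partial V\leqslant\iiint wf\,(b\,\fa'\cdot\partial\psi-\psi_t).
\]
Only the small derivatives of $\psi$ remain. As $\partial V=\xi-\eta-\partial\psi$, it follows from \eqref{psi}, \eqref{flux} and \eqref{I} that
\begin{equation}\label{diss}
\iiint_{\Sk}\tilde w\,(\fa-\fa')\cdot(\xi-\eta)\leqslant\frac\gamma R\iiint_{\Sk}E\leqslant\gamma\,\tau^r|\Sk| .
\end{equation}
Let $X=|\xi-\eta|_E$. By \eqref{A2}, \eqref{A3} and Young's inequality $2\tau^{r-1}X\leqslant L^{-1}X^r+\gamma\tau^r$,
\[
(\fa-\fa')\cdot(\xi-\eta)\geqslant E\big(L^{-1}X^r-\tau^{r-1}X\big)\geqslant\tau^{r-1}EX-\gamma\tau^rE .
\]
Moreover $|\xi-\eta|\leqslant\sqrt N\,EX$, because $\K_E\subset E\K$. We insert these inequalities in \eqref{diss} and use \eqref{I} again. Since $|\partial\psi|\leqslant\sqrt N\tau$, we find for a.e. $k>0$
\begin{equation}\label{II}
\iiint|\partial f|\leqslant\gamma\,\tau\,|\Sk| .
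\end{equation}

\medskip\noindent\emph{Step 4. A Poincar\'e inequality along the diagonal.}
Let $k\geqslant1/8$. For fixed $(h,t)$ put $f_h(y):=f(y+h,y,t)$, so that $Df_h(y)=\partial f(y+h,y,t)$. We claim that for a.e. $(y,h,t)$ at least one of the numbers $f_h(y+ih)$, $i=0,\dots,7$, is zero. Otherwise the points $y,y+h,\dots,y+8h$ lie in the base of $\Q$, and
\[
u(y+(i+1)h,t)-u(y+ih,t)>H(h)+\tfrac18,\qquad i=0,\dots,7 .
\]
Summing gives $u(y+8h,t)-u(y,t)>H(8h)+1$. By \eqref{hyp} this can happen only on a null set, which proves the claim. Consequently
\[
\int f_h\,dy\leqslant\sum_{i=0}^6\int|f_h(y+(i+1)h)-f_h(y+ih)|\,dy\leqslant7|h|\int|Df_h|\,dy .
\]
By \eqref{supp}, $f_h=0$ unless $|h|<1/\vartheta$. Integrating in $h$ and $t$ and using \eqref{II}, we get a constant $\gamma_1\geqslant1$, depending only on the data, such that
\begin{equation}\label{ode}
Y(k)\leqslant\frac{\gamma_1\tau}{\vartheta}\,|\Sk|=-\frac{\gamma_1\tau}{\vartheta}\,Y'(k)\qquad\text{for a.e. }k\geqslant\tfrac18 .
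\end{equation}

\medskip\noindent\emph{Step 5. Conclusion.}
By \eqref{supp}, $Y(1/8)\leqslant\gamma R^{2N+1}$. Integrating \eqref{ode},
\[
Y(1/4)\leqslant\gamma R^{2N+1}\exp\Big(-\frac{\vartheta}{8\gamma_1\tau}\Big)=\gamma\,\tau^{\frac{\gamma_0}{8\gamma_1}-r(2N+1)} .
\]
We choose $\gamma_0=8\gamma_1(r(2N+1)+1)$, so that $Y(1/4)\leqslant\gamma\tau$. Then we choose $\tau_0$ so small that, for $\tau\leqslant\tau_0$, we have $\vartheta\leqslant1$ and $2/R\leqslant1/8$, and \eqref{supV} with $k=1/4$ gives $\sup V\leqslant3/8$. For $H(y)<1$ and $|t|<1$ this yields \eqref{concl}.
\end{proof}

We now iterate over the scales.

\begin{lemma}\label{lem-iter}
Let $0<\tau\leqslant\tau_0$ and $\Gamma:=24\tau^{-r}$. Let $M\geqslant\mu$ and $\lambda$ be positive, and let $\Q^M_{\Gamma\lambda}(z_0)\Subset\Omega_T$ have width at most $d$. Assume that $\osc u\leqslant\lambda$ in this cylinder, that $b\lambda\leqslant L$, and that $\omega(d)\leqslant\tau^{r-1}$. Define
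\[
\tau_j:=\max\Big\{2^{-\frac j{2r}}\tau,\ \omega\big(2^{-\frac{j+1}2}d\big)^{\frac1{r-1}}\Big\},\qquad M_0:=M,\qquad M_{j+1}:=(1+\vartheta(\tau_j))^qM_j .
\]
If $G$ is outward at all the levels $M_j$, then for every $j\geqslant0$
\begin{equation}\label{iter}
u(x,t)-u(y,t)\leqslant H_{M_j}(x-y)+2^{-j}\lambda\qquad\text{in }\Q^M_{\Gamma\lambda/2}(z_0).
\end{equation}
\end{lemma}

\begin{proof}
Note that $\tau_j\leqslant\tau$. Set
\[
\lambda_j=2^{-j}\lambda,\qquad s_j=3\tau_j^{-r}\lambda_j,\qquad\varrho_0=\Gamma\lambda,\qquad\varrho_{j+1}=\varrho_j-s_j .
\]
Since $s_j\leqslant2^{-j/2}\Gamma\lambda/8$, we have $\varrho_j>\Gamma\lambda/2$ for all $j$. We prove by induction that the inequality in \eqref{iter} holds in $\Q_j:=\Q^M_{\varrho_j}(z_0)$. For $j=0$ this is true because $\osc u\leqslant\lambda$.

Assume it for some $j$, and let $z\in\Q_{j+1}$. Since $M_j\geqslant M$ and $\varrho_{j+1}^2+s_j^2\leqslant\varrho_j^2$,
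\[
\Q^{M_j}_{s_j}(z)\subset\Q^M_{s_j}(z)\subset\Q_j .
\]
The width of $\Q^{M_j}_{s_j}(z)$ is at most $2^{-j/2}d/8\leqslant2^{-(j+1)/2}d$. So Lemma \ref{lem-step} applies with $\tau_j$, $M_j$ and $\lambda_j$. It gives
\begin{equation}\label{next}
u(x,t)-u(y,t)\leqslant(1+\vartheta(\tau_j))H_{M_j}(x-y)+\lambda_{j+1}
\end{equation}
for $(y,t)\in\Q^{M_j}_{\lambda_j}(z)$ and $(x,t)\in\Q^{M_j}_{s_j}(z)$. For the same $(y,t)$ and the remaining $(x,t)\in\Q_j$ we have $H_{M_j}(x-y)\geqslant s_j-\lambda_j\geqslant\lambda_j/\vartheta(\tau_j)$. For these points \eqref{next} follows directly from the induction hypothesis. Countably many cylinders $\Q^{M_j}_{\lambda_j}(z)$ cover $\Q_{j+1}$, so \eqref{next} holds in $\Q_{j+1}$. Finally, $(1+\vartheta(\tau_j))H_{M_j}\leqslant H_{M_{j+1}}$ by \eqref{incl}.
\end{proof}

\begin{lemma}\label{lem-lip}
There are $\varepsilon>0$ and $\Gamma\geqslant1$, depending only on the data, with the following property. Let $M\geqslant\mu$ and $\lambda$ be positive, and let $\Q^M_{\Gamma\lambda}(z_0)\Subset\Omega_T$ have width at most $d$. Assume that $\osc u\leqslant\lambda$ in this cylinder, that $b\lambda\leqslant L$, that $\mathcal D(2d)\leqslant\varepsilon$, and that $G$ is outward at level $2M$. Then $\Phi(Du)\leqslant2M$ a.e. in $\Q^M_{\Gamma\lambda/2}(z_0)$.
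\end{lemma}

\begin{proof}
Let $\tau\leqslant\tau_0$ and $\varepsilon\leqslant\tau\log2$. Since $\omega(d)^{\frac1{r-1}}\log2\leqslant\mathcal D(2d)$, we have $\omega(d)\leqslant\tau^{r-1}$. The function $\vartheta$ is increasing on $[0,\tau_0]$, where $\vartheta(0):=0$. Therefore
\[
\sum_{j\geqslant0}\vartheta(\tau_j)\leqslant\sum_{j\geqslant0}\vartheta\big(2^{-\frac j{2r}}\tau\big)+\frac2{\log2}\int_0^d\vartheta\big(\omega(s)^{\frac1{r-1}}\big)\frac{ds}s\leqslant\gamma\big(\vartheta(\tau)+\varepsilon\big).
\]
We fix $\tau$, and then $\varepsilon$, so that this sum is at most $q^{-1}\log2$, and we take $\Gamma=24\tau^{-r}$. Then $M_j\leqslant2M$ for all $j$. Letting $j\to\infty$ in \eqref{iter} gives $u(x,t)-u(y,t)\leqslant H_{2M}(x-y)$. Hence $Du\cdot h\leqslant H_{2M}(h)$ for all $h$, that is, $Du\in\K_{2M}$ a.e.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
By Lemma \ref{lem-adm} the preceding lemmas apply with $G=0$. We may assume that the oscillations denoted by $\lambda$ below are positive.

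\subsubsection{H\"older continuity in space}
Choose $\tau\leqslant\tau_0$ with $(1+\vartheta(\tau))^q\leqslant2^{\frac1\beta-1}$, and put $\varepsilon_\beta=\tau^{r-1}$ and $\lambda=\osc_{\Omega_T}u$. If $\omega(0+)<\varepsilon_\beta$, the hypotheses of Lemma \ref{lem-iter} hold for large $M$, uniformly for $z_0$ in a compact set. By \eqref{incl}, $H_{M_j}\leqslant2^{j(\frac1\beta-1)}H_M$. If $h:=H_M(x-y)/\lambda\in(0,1]$, take $j$ with $2^{-j-1}<h^\beta\leqslant2^{-j}$. Then \eqref{iter} gives
\[
|u(x,t)-u(y,t)|\leqslant3\lambda\big(H_M(x-y)/\lambda\big)^\beta\qquad\text{in }\Q^M_{\Gamma\lambda/2}(z_0).
\]
For $h>1$ this inequality is trivial.

\subsubsection{The gradient estimate}
Take $\varepsilon$ and $\Gamma$ from Lemma \ref{lem-lip}, $\lambda$ as in \eqref{main}, and
\[
M:=\mu+(2\Gamma)^q\sum_{i=1}^N\Phi\Big(\frac\lambda{\rho_i}e_i\Big)+\frac{2\Gamma^2\lambda^2}\theta .
\]
By \eqref{doubling}, $\pm2\Gamma\lambda\rho_i^{-1}e_i\in\K_M$. So $H_M(x)<\Gamma\lambda$ implies $|x_i|<\rho_i/2$ for all $i$. Also $\Gamma^2\lambda^2/M\leqslant\theta/2$. Hence $\Q^M_{\Gamma\lambda}(z)\subset Q_{\vec\rho,\theta}(z_0)$ for every $z\in Q_{\vec\rho/2,\theta/2}(z_0)$. Lemma \ref{lem-lip} with $d=2|\vec\rho\,|$ gives $\Phi(Du)\leqslant2M$ a.e. in $Q_{\vec\rho/2,\theta/2}(z_0)$, which is \eqref{main}. Since $\mathcal D(\rho)\to0$ as $\rho\to0$, it follows that $Du\in L^\infty_{loc}(\Omega_T)$.

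\subsubsection{Continuity in time}
Let $v=u$ if $b=0$, and $v=e^{bu}/b$ if $b>0$. Mollifying and using \eqref{moll}, we find $v_t=\dv(e^{bu}\sigma)$. We test this equation with a spatial mollifier of radius $\rho$ centred at $x$. If $u$ is $\beta$-H\"older in space, with $\beta\leqslant1$, we obtain locally, for a.e. $s<t$,
\[
|v(x,t)-v(x,s)|\leqslant C\rho^\beta+C\rho^{-N-1}\int_s^t\!\!\int_{B_\rho(x)}|\sigma| .
\]
By \eqref{A1} and \eqref{incl}, $|\sigma|\leqslant C(1+\Phi(Du))^{1-1/q}$, so $\sigma\in L^{q/(q-1)}_{loc}$. The last term is thus at most $C\rho^{-N-1}|t-s|^{1/q}$, and $\rho=|t-s|^{\frac1{q(N+1+\beta)}}$ gives H\"older continuity in time. In case (ii) we have $\beta=1$ and $\sigma\in L^\infty_{loc}$. The last term is then at most $C|t-s|/\rho$, and we take $\rho=|t-s|^{1/2}$. \qed

\subsection{Proof of Theorem \ref{th2}}
Here $b=0$ and $\sigma_i=a_ig_i(z,|D_iu|)\sgn D_iu$. The constants $\gamma$ may also depend on $p$, $\alpha$ and $\kappa$. For $s\geqslant1$ we have $L^{-1}s^{p-1}\leqslant g_i(z,s)\leqslant Ls^{q-1}$.

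\subsubsection{Proof of \eqref{moll}}
We adapt the usual mollification argument, see \cite{ELM}. Let $\mathcal E_i=|D_iu|\,g_i(\cdot,|D_iu|)$. Fix $z$ and put $s=|D_iu_\delta(z)|$. Since $u$ is bounded, $s\leqslant C/\delta$. Let $z',z''\in B_\delta(z)$, and suppose first that $s\geqslant2$. As $\delta^{\alpha-q\kappa}\to0$, condition \eqref{gcont} gives $g_i(z',s)\leqslant2g_i(z'',s)$ for small $\delta$. Hence
\[
\mathcal E_i(z'')\geqslant\big(|D_iu(z'')|-\tfrac s2\big)_+\,g_i(z'',\tfrac s2)\geqslant2^{-q}\big(|D_iu(z'')|-\tfrac s2\big)\,g_i(z',s).
\]
Averaging in $z''$ against the mollifier, we get $s\,g_i(z',s)\leqslant\gamma(1+(\mathcal E_i)_\delta(z))$. This bound is trivial for $s<2$. Since $g_i(z',\cdot)$ is increasing, $|\sigma_i(z')|\,s\leqslant L(\mathcal E_i(z')+s\,g_i(z',s))$. Averaging in $z'$ gives
\[
|(\sigma_i)_\delta\,D_iu_\delta|\leqslant\gamma\big(1+(\mathcal E_i)_\delta\big),
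\]
and \eqref{moll} follows from Vitali's theorem.

\subsubsection{Splitting of the flux}
As in \cite{HO}, we replace the growth by a $p$-growth above a threshold. Here the remainder is kept in the equation, as the field $G$.

Fix $\nu$ with $\kappa/\alpha<\nu<1/q$, and let $z_0$ vary in a compact subset of $\Omega_T$. Below, $M\geqslant L$ is large, independently of $z_0$. Define $\ell_i$ by $\ell_i\,g_i(z_0,\ell_i)=M$, so that
\begin{equation}\label{ell}
1\leqslant(M/L)^{1/q}\leqslant\ell_i\leqslant(LM)^{1/p}.
\end{equation}
We work in $\mathcal U=\{|x-x_0|<M^{-\nu},\ |t-t_0|<M^{-\nu}\}$ in place of $\Omega_T$. Since $M^{\kappa-\alpha\nu}\to0$, condition \eqref{gcont} gives $M/2\leqslant\ell_i\,g_i(z,\ell_i)\leqslant2M$ in $\mathcal U$. Set
\[
\Phi(\xi)=M\max_i\Big|\frac{\xi_i}{\ell_i}\Big|^p,\qquad
\hat g_i(z,s)=\begin{cases}g_i(z,s),&s\leqslant6\ell_i,\\ g_i(z,6\ell_i)\big(\frac s{6\ell_i}\big)^{p-1},&s>6\ell_i,\end{cases}
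\]
and $A_i(z,\xi)=a_i(z)\,\hat g_i(z,|\xi_i|)\sgn\xi_i$. Then $\Phi(Du)\in L^1_{loc}$, so $(u,\sigma)$ is admissible. Also $\hat g_i(z,\cdot)\in\mathcal G(p,q)$ and $\hat g_i\leqslant g_i$.

For $M'\geqslant M$ put $\ell_i'=(M'/M)^{1/p}\ell_i$. Then $|\xi|_{M'}=\max_i|\xi_i|/\ell_i'$ and $H_{M'}(x)=\sum_i\ell_i'|x_i|$. For $z,z'\in\mathcal U$ and $s\leqslant\ell_i'$,
\[
\gamma^{-1}M'\leqslant\ell_i'\,\hat g_i(z,\ell_i')\leqslant\gamma M',\qquad\ell_i'\,|\hat g_i(z,s)-\hat g_i(z',s)|\leqslant\gamma M^\kappa|z-z'|^\alpha M' .
\]
The second estimate follows from \eqref{gcont}, applied at $\min(s,6\ell_i)$. Together with Lemma \ref{lem-mono}, these bounds give \eqref{A1}--\eqref{A3} in $\mathcal U$, with $\gamma$ in place of $L$ and with
\[
\mu=M,\qquad r=\max(2,q),\qquad\omega(s)=\gamma M^\kappa s^\alpha .
\]
The component $G_i=\sigma_i-A_i(z,Du)$ has the sign of $D_iu$, and vanishes where $|D_iu|\leqslant6\ell_i$. Since $3\K_{2M}\subset\{|\zeta_i|\leqslant6\ell_i\text{ for all }i\}$, the field $G$ is outward at level $2M$.

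The constants $\varepsilon$ and $\Gamma$ of Lemma \ref{lem-lip} therefore do not depend on $M$. Let $\lambda=1+\osc_{\Omega_T}u$. For large $M$ we have $\Q^M_{\Gamma\lambda}(z_0)\Subset\mathcal U$, by \eqref{ell} and $\nu<1/q$. We also have $\mathcal D(4M^{-\nu})\leqslant\varepsilon$, because $\kappa<\alpha\nu$. Lemma \ref{lem-lip} now gives $|D_iu|\leqslant2\ell_i\leqslant2(LM)^{1/p}$ in $\Q^M_{\Gamma\lambda/2}(z_0)$. By \eqref{ell}, this cylinder contains a backward cylinder with vertex $z_0$ whose size does not depend on $z_0$. Hence $Du\in L^\infty_{loc}(\Omega_T)$. \qed

\subsection{Proof of Theorem \ref{th3}}

\subsubsection{Solutions bounded away from zero}
Put $u=\log U$ and $\sigma_i=a_i|D_iu|^{p_i-2}D_iu$. Equation \eqref{trudinger} reads $U_t=\dv(U\sigma)$. Mollifying it and dividing by $U_\delta$, we get
\[
\partial_t\log U_\delta=\dv\frac{(U\sigma)_\delta}{U_\delta}+\frac{(U\sigma)_\delta\cdot DU_\delta}{U_\delta^2}.
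\]
Since $D_iU\in L^{p_i}_{loc}$ and $\sigma_i\in L^{p_i/(p_i-1)}_{loc}$, we can let $\delta\to0$ and obtain $u_t=\dv\sigma+\sigma\cdot Du$. On each compactly contained cylinder, $u$ is thus a bounded weak solution of \eqref{eq} with $b=1$. The structure conditions hold with $\omega(0+)=0$, by Section \ref{ex1}. We enlarge $L$ so that $\osc u\leqslant L$, and Theorem \ref{th1} gives (i).

\subsubsection{Non-negative solutions}
Let $a_i\equiv1$ and $\bar p<N$. We use two known estimates for non-negative local weak solutions.

\smallskip\noindent(a) \cite[Theorem 1.1]{CHSS}, with $m_i=n_i=1/(p_i-1)$, $q_i=p_i$ and $m=\min_im_i$. The solution $U$ is locally bounded. If $Q_{8\vec\rho,8\theta}(z)\subset\Omega_T$, then
\[
\sup_{Q_{\vec\rho/2,\theta/2}(z)}U\leqslant C(N,p_i,\vec\rho,\theta)\,\|U\|_{L^{m+1}(Q_{\vec\rho,\theta}(z))}.
\]
(b) \cite[Theorem 1.1]{CGS}. Let $K_\rho(y)=\{|x_i-y_i|<\rho^{\bar p/p_i}\text{ for all }i\}$. There are $\delta_o,\nu\in(0,1)$ and $C>1$, depending only on $N$ and the $p_i$, such that if $K_{4\rho}(y)\times(s,s+(4\rho)^{\bar p}]\subset\Omega_T$, then
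\[
\Big(\frac1{|K_\rho|}\int_{K_\rho(y)}U^\nu(x,s)\,dx\Big)^{1/\nu}\leqslant C\inf_{K_{2\rho}(y)}U(\cdot,t)\qquad\text{for }\ \tfrac12\delta_o\rho^{\bar p}<t-s<\delta_o\rho^{\bar p}.
\]

Let $P$ be the open set of points near which $U$ has a positive essential infimum. By (a) and part (i), $U$ is continuous and locally Lipschitz in $x$ on $P$. It remains to show that $U$ has essential limit zero at each point $z_0\notin P$.

Let $(y,t)\notin P$. We apply (b) with $\frac34\delta_o\rho^{\bar p}=t-s$, and find that $U=0$ a.e. in the open set
\[
\big\{(x,s):\ 0<t-s<h_0,\ |x_i-y_i|<(t-s)^{1/p_i}\text{ for all }i\big\}.
\]
Here $h_0>0$ is locally uniform in $(y,t)$. No point of this set belongs to $P$, so the argument can be repeated. Let $(x,s)$ be close to $z_0$ with $s<t_0$, and divide the segment from $z_0$ to $(x,s)$ into $n$ equal parts. Since $p_i>1$, we have $|x_i-x_{0,i}|/n<((t_0-s)/n)^{1/p_i}$ for large $n$. After $n$ repetitions we see that $U=0$ near $(x,s)$.

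So $U=0$ a.e. in a full backward cylinder with vertex $z_0$. We now apply (a) to cylinders of a fixed small size with vertex $(x_0,t_0+h)$. The right-hand side tends to zero as $h\downarrow0$, and the cylinder on the left is a neighbourhood of $z_0$. This proves (ii). \qed

\section{Examples}\label{examples}

\subsection{Example \eqref{model} - Anisotropic and Orlicz Growth.}\label{ex1}
Let $B_1,\dots,B_n$ be constant matrices with $N$ columns and $\bigcap_k\ker B_k=\{0\}$. Let $g_k\in\mathcal G(p,q)$ and $\varphi_k(s)=\int_0^sg_k$. Let the $a_k$ be measurable with values in $[L^{-1},L]$, and let $|a_k(x,t)-a_k(y,t)|\leqslant\omega_0(|x-y|)$ with $\omega_0$ non-decreasing. Consider
\[
\Phi(\xi)=\sum_{k=1}^n\varphi_k(|B_k\xi|),\qquad A(x,t,\xi)=\sum_{k=1}^na_k(x,t)\,g_k(|B_k\xi|)\,\frac{B_k^TB_k\xi}{|B_k\xi|}.
\]
We have $p\varphi_k(s)\leqslant sg_k(s)\leqslant q\varphi_k(s)$, which gives \eqref{doubling}. For $M>0$ put $\ell_k=\varphi_k^{-1}(M)$. Then $pM\leqslant\ell_kg_k(\ell_k)\leqslant qM$ and, by convexity,
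\[
\max_k\frac{|B_k\xi|}{\ell_k}\leqslant|\xi|_M\leqslant n\max_k\frac{|B_k\xi|}{\ell_k}.
\]
For $\xi,\eta\in\K_M$ it follows that $\sum_kg_k(|B_k\xi|)|B_k\eta|\leqslant nqM$. This proves \eqref{A1}, and \eqref{A3} with $\omega=nq\,\omega_0$. Lemma \ref{lem-mono}, applied to each term, proves \eqref{A2} with $r=\max(2,q)$. Here $\mu=0$, and the structural constant depends only on $n$, $p$, $q$ and $L$.

The choice $B_i\xi=\xi_i$ and $g_i(s)=s^{p_i-1}$ gives \eqref{model}. Other choices give orthotropic Orlicz growth, block structures such as $|D'u|^p+|D''u|^q$, and energies such as $|D_1u|^{p_1}+|D_2u|^{p_2}+|D_1u-D_2u|^{p_3}$. If the $a_k$ depend only on $t$, then \eqref{main} holds on all cylinders. In that case every bounded solution in $\R^N\times(-\infty,T)$ is constant.

\subsection{Example \eqref{variable} - Variable Exponents and Double Phase.}
Let $g_i(z,s)=s^{p_i(z)-1}$, where $p_i:\Omega_T\to[p,q]$ is $\alpha$-H\"older continuous. Fix $\kappa\in(0,\alpha/q)$. On any subcylinder where $\osc p_i\leqslant\kappa/2$ for all $i$, condition \eqref{gcont} follows from the mean value theorem. By Theorem \ref{th2}, bounded solutions are locally Lipschitz in $x$, with no relation between the functions $p_1,\dots,p_N$.

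Now let $g_i(z,s)=s^{p_i-1}+c_i(z)s^{q_i-1}$, where $1<p_i\leqslant q_i$ and $c_i\geqslant0$ is bounded and $\alpha$-H\"older continuous. Since $s^{q_i-1}=s^{p_i-1}(s^{p_i})^{q_i/p_i-1}$, condition \eqref{gcont} holds with $\kappa=\max_iq_i/p_i-1$. Theorem \ref{th2} therefore applies when
\[
\frac{q_i}{p_i}<1+\frac{\alpha}{\max_jq_j},\qquad i=1,\dots,N .
\]
This limits the gap between the two phases in each direction, while the $p_i$ can be prescribed freely.

\subsection{Example \eqref{trudinger} - Doubly Nonlinear Anisotropic Equations.}
Up to constant factors, the doubly nonlinear anisotropic equation of \cite{CHSS} is
\[
U_t-\sum_{i=1}^ND_i\big(U^{(m_i-1)(p_i-1)}|D_iU|^{p_i-2}D_iU\big)=0,\qquad m_i>0,\quad p_i>1 .
\]
Equation \eqref{trudinger} with $a_i\equiv1$ is the case $m_i(p_i-1)=1$ for all $i$, which is covered by Theorem \ref{th3}. For other $m_i$ we obtain only a conditional statement: a weak solution is locally Lipschitz in $x$ in any open set where it is continuous and positive. Indeed, it solves \eqref{model} there, with the continuous coefficients $a_i=U^{(m_i-1)(p_i-1)}$. Theorem \ref{th1}(i) shows that these coefficients are H\"older continuous, and then Theorem \ref{th1}(ii) applies.

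\end{document}
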